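\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbf{Z}}\newcommand{\Q}{\mathbf{Q}}\newcommand{\F}{\mathbf{F}}
\newcommand{\Qp}{\mathbf{Q}_p}\newcommand{\Zp}{\mathbf{Z}_p}\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rG}{\mathrm{G}}\newcommand{\rK}{\mathrm{K}}\newcommand{\rZ}{\mathrm{Z}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\cZ}{\mathcal{Z}}\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}\newcommand{\e}{\mathbf{e}}\newcommand{\eps}{\epsilon}
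\newcommand{\tL}{\widetilde{\Lambda}}\newcommand{\tM}{\widetilde{M}}\newcommand{\bM}{\mathbf{M}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\pma}[1]{\begin{pmatrix}#1\end{pmatrix}}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cind}{c-Ind}

\title{Finite presentation of some supersingular representations of $\GL_3(\Qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p\ge5$ and let $\rhobar$ be a three-dimensional mod $p$ representation of the absolute Galois group of $\Qp$. We prove that the representation of $\GL_3(\Qp)$ attached to $\rhobar$ by mod $p$ automorphic forms is finitely presented, as are all of its subquotients. In particular, $\GL_3(\Qp)$ has finitely presented supersingular representations, so the theorem of Schraen and Wu for $\GL_2(K)$, $K\ne\Qp$, does not extend to this group. The proof combines filtrations of Iwasawa algebras indexed by the Bruhat--Tits building with a vanishing theorem on projective surfaces.
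\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $K/\Qp$ be a finite extension. A smooth mod $p$ representation of $\GL_n(K)$ with a central character is \emph{finitely presented} if it is the cokernel of a map
\[
\cind_{\GL_n(\cO_K)K^\times}^{\GL_n(K)}W_1\longrightarrow\cind_{\GL_n(\cO_K)K^\times}^{\GL_n(K)}W_0
\]
with $W_0$ and $W_1$ finite dimensional. Such a representation is described by finitely many data. All irreducible admissible representations of $\GL_2(\Qp)$ have this property \cite{BL,Bre}, and this is a basic input to the $p$-adic local Langlands correspondence for that group \cite{Col}.

The irreducible admissible representations of $\GL_n(K)$ are built by parabolic induction from the \emph{supersingular} ones \cite{Her}. For us, supersingular representations are irreducible and admissible by definition. It is natural to ask whether they are finitely presented.

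For $n=2$ the answer is negative as soon as $K\neq\Qp$: no supersingular representation is finitely presented. This was proved by Schraen \cite{Sch} for quadratic $K$ and by Wu \cite{Wu} in general. Their arguments are specific to rank one. To our knowledge, the question had not been decided for any supersingular representation of $\GL_3(\Qp)$.

\subsection{Result and method}
Assume from now on that $p\ge5$. For a continuous $\rhobar:\mathrm{Gal}(\overline{\Q}_p/\Qp)\to\GL_3(\F)$ over a finite field $\F$ of characteristic $p$, let $\pi(\rhobar)$ be the candidate for the mod $p$ local Langlands correspondence constructed in \cite{CEG}, for any choice of global data. It is a Hecke eigenspace of mod $p$ automorphic forms on a definite unitary group.

\begin{thm}[Theorem \ref{thm:main} and Corollary \ref{cor:nilp}]\label{thm:intro}
Let $\pi$ be one of the following representations of $\GL_3(\Qp)$:
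\begin{enumerate}
\item $\pi(\rhobar)$, for any $\rhobar$;
\item the reduction of an invariant unit ball in an admissible unitary Banach representation with a central character and an infinitesimal character.
\end{enumerate}
Then every subquotient of $\pi$ is finitely presented.
\end{thm}

\begin{cor}[Corollary \ref{cor:ss}]
There are finitely presented supersingular representations of $\GL_3(\Qp)$ over $\overline{\F}_p$.
\end{cor}

No genericity is imposed on $\rhobar$. We do not know whether every supersingular representation of $\GL_3(\Qp)$ is covered by the theorem. Remark \ref{rmk:other} explains where $n=3$ is used.

We describe the proof. As in \cite{SS}, we approximate $\pi$ by finite dimensional coefficient systems on the building, indexed by a level $N$. Passing from level $N$ to level $N+1$ adds generators, relations, and relations among relations. These are dual to $H^0$, $H^1$ and $H^2$ of a sheaf on a space $\cX$, which is glued from multigraded Rees rings of Iwasawa algebras, one for each facet. We must show that $H^0$ and $H^1$ are negligible for large $N$ (Proposition \ref{prop:crit}).

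The infinitesimal character forces the sheaf to live on a closed subset $\cZ\subset\cX$. At a vertex, $\cZ$ consists of the traceless matrices $X$ such that the pencil spanned by $X$ and its Frobenius twist is nilpotent. The idea of extracting such equations from Casimir elements is due to Sorgdrager, who used it to bound Gelfand--Kirillov dimensions for $\GL_2$, first for Banach representations \cite{Sor1} and then in families \cite{Sor2}. It was applied to finite length for $\GL_2$ in \cite{DLLM}. We prove the multigraded version that we need in Proposition \ref{prop:cas}.

The set $\cZ$ has an unstable part and a stable part. The unstable part contributes nothing for large $N$, by a weight argument in the style of \cite{Kem,Tel}. The stable part is a union of projective surfaces. The main computation (Proposition \ref{prop:ample}) shows that raising the level twists our sheaves by a line bundle which, after a bounded correction, is \emph{anti-ample} on these surfaces. Serre duality then leaves only $H^2$, provided that the sheaves have enough depth. We obtain the depth from the fact that representations of Gelfand--Kirillov dimension at most two have no stable support (Proposition \ref{prop:small}).

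\subsection{Notation}
Let $\rG=\GL_3(\Qp)$, $\rK=\GL_3(\Zp)$, and let $\rZ$ be the center of $\rG$. Representations of $\rG$ over the finite field $\F$ are smooth and have a central character. If $\pi$ is admissible, its dual $M=\pi^\vee$ is finitely generated over $\Lambda(U)=\F[\![U]\!]$ for every compact open $U\subset\SL_3(\Qp)$. We write $\dim M$ for its Gelfand--Kirillov dimension.

We index the coordinates of $\Z^3$ by $\Z/3$, with standard basis $\eps_0,\eps_1,\eps_2$ and $\one=(1,1,1)$, and we order $\Z^3$ coordinatewise. The standard basis of column vectors is $\e_1,\e_2,\e_3$, and $E_{ab}$ are the elementary matrices. In characteristic $p$, the superscript $(p)$ raises all entries to the $p$th power. A subspace is \emph{rational} if it is defined over $\Fp$. For a vector $v$ with $r$ entries, $\delta(v)=\det(v,v^{(p)},\dots,v^{(p^{r-1})})$. It is non-zero if and only if $v$ lies in no proper rational subspace. Points are taken in algebraically closed fields or their rank one valuation rings, so we may extract roots.

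\section{Representation theory}

\subsection{Preliminaries}
A \emph{facet} is a non-empty simplex of the building of $\mathrm{PGL}_3(\Qp)$. A vertex $y$ defines a lattice $\mathfrak g_y\subset\mathfrak{sl}_3(\Qp)$, and we put $v_y(A)=\max\{j:A\in p^j\mathfrak g_y\}$. The standard chamber $C$ has vertices $x_0$, $x_1=\diag(p^{-1},1,1)x_0$ and $x_2=\diag(p^{-1},p^{-1},1)x_0$, where $\mathfrak g_{x_0}=\mathfrak{sl}_3(\Zp)$. The vertex $x_i$ has type $i$. Using types, we restrict elements of $\Z^3$ to $\Z^F$ for any facet $F$.

Let $U_F=\exp(p\bigcap_{y\in F}\mathfrak g_y)$, a uniform group. For $y\in F$ put $d_y(\exp A)=p^{v_y(A)-1}$. We name the elements $\exp(A)-1\in\Lambda(U_C)$, for $A$ in a basis of $\log U_C$, as follows:
\[
\begin{array}{c|ccccccc}
A&pE_{12}&pE_{23}&p^2E_{31}&p^2E_{21}&p^2E_{32}&pE_{13}&p(E_{aa}-\tfrac13),\ a=1,2\\ \hline
\exp(A)-1&P_1&P_2&P_0&Q_1&Q_2&Q_0&h_a
\end{array}
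\]
Their degrees $d=(d_{x_0},d_{x_1},d_{x_2})$ are
\begin{equation}\label{eq:deg}
d(h_a)=\one,\qquad d(P_i)=\one+(p-1)\eps_i,\qquad d(Q_i)=p\one-(p-1)\eps_i .
\end{equation}

Let $U$ be either $U_{F'}$ with $F'\supset F$, or $U_x^{p^m}$ with $x\in F$ and $m\ge1$. It has an ordered basis $g_1,\dots,g_8$ obtained from a translate of the basis above by rescaling with powers of $p$. Put $b_i=g_i-1$. For $y\in F$, let $\Fil^N_y\subset\Lambda(U)$ be the closed span of the products $\prod(u_j-1)$ with $u_j\in U$ and $\sum d_y(u_j)\ge N$. Define
\[
\tL_F(U)=\bigoplus_{n\in\Z^F}\ \bigcap_{y\in F}\Fil_y^{n_y},\qquad \tL_F=\tL_F(U_F).
\]
Let $t_y$ be the element $1$ placed in degree $-1$ at $y$ and $0$ at the other vertices. It is central. Put $\hbar=\prod_{y\in F}t_y$ and $t_i=t_{x_i}$.

\begin{lem}\label{lem:rees}
\begin{enumerate}
\item $\tL_F(U)/\hbar$ is the commutative ring $\F[b_1,\dots,b_8,(t_y)_{y\in F}]/(\hbar)$.
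\item $\tL_F(U)$ is graded Noetherian, and its finitely generated graded modules have finite free resolutions of length at most $11$.
\item Modulo $\hbar^\ell$, large $p$-powers of homogeneous elements are central. In particular, for $m\gg0$ the ring $\tL_F/\hbar^\ell$ is finite over the central image of $\tL_F(U_x^{p^m})$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $d_y(g^p)=pd_y(g)$ and $d_y([g,g'])\ge pd_y(g)d_y(g')>d_y(g)+d_y(g')$. Also $d_y(\prod g_i^{a_i})=\min d_y(g_i^{a_i})$. So $\gr_y\Lambda(U)$ is commutative and generated by the $b_i$. It has growth of degree $8$, so it is a polynomial ring. Thus $\Fil_y^N$ is the closed span of the ordered monomials in the $b_i$ of $y$-degree at least $N$, and (1) follows.

Each graded piece of $\tL_F(U)$ is complete for the $\hbar$-adic filtration, so (1) gives the Noetherian property. The $t_y$ form a central regular sequence whose quotient is a polynomial ring in $8$ variables. This bounds the length of minimal resolutions and proves (2).

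For (3), $\mathrm{ad}(f)$ is nilpotent modulo $\hbar^\ell$ by (1), and $\mathrm{ad}(f^{p^j})=\mathrm{ad}(f)^{p^j}$.
\end{proof}

\subsection{Sheaves attached to a representation}
Let $\cX_F$ be the set of homogeneous prime ideals of $\tL_F/\hbar$, with the Zariski topology. Shrinking $U$ gives a finite radicial map of rings, so it does not change $\cX_F$. For $F'\subset F$, inverting the $t_y$ with $y\notin F'$ identifies $\cX_{F'}$ with an open subset of $\cX_F$. Gluing gives a space $\cX$ with an action of $\rG$, and $\cX_F\cap\cX_{F'}=\cX_{F\cap F'}$.

A geometric point of $\cX_C$ is a tuple $(P,Q,h,t)$ with $t_0t_1t_2=0$, taken modulo the torus $\mathbf G_m^3$ that defines the grading. The \emph{facet of a point} is the set of $y$ with $t_y=0$. Let $D_y\subset\cX$ be the closed set where $t_y=0$. These sets form a locally finite cover, and those of a given type are disjoint.

Let $\pi$ be admissible and $M=\pi^\vee$. A \emph{good filtration} at $F$ is a finitely generated graded $\tL_F$-submodule $\tM_F=\bigoplus_nM_F(n)$ of $M[t_y^{\pm1}]_{y\in F}$ which becomes everything after inverting $\hbar$. Each $M_F(n)$ is open in $M$, and these subspaces form a basis of neighborhoods of $0$. Any two good filtrations are commensurable by powers of $\hbar$, so the support of $\tM_F/\hbar$ does not depend on the choice.

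We choose good filtrations for all $F$ which are $\rG$-equivariant and compatible with the above localizations. This is done by induction on $\dim F$, for one facet in each orbit. For a vertex, start with any finite set of generators of $M$. Otherwise, for each face $F'$ of codimension one, take homogeneous generators of $\tM_{F'}$ over $\tL_{F'}(U_F)$. Give them a degree at the remaining vertex so negative that they belong to the filtrations of all other faces. Let $\tM_F$ be generated by these elements and their conjugates under the stabilizer of $F$. It is finitely generated because $U_F\rZ$ has finite index in that stabilizer.

For $n\le n'$ in $\Z^3$, the degree $n$ part of $\tM_F/t^{n'-n}$ is $M_F(n)/M_F(n')$. By Lemma \ref{lem:rees}(3), we can localize this module on $\cX_F$. The degree $n$ parts glue to a sheaf $\cM(n,n')$ on $\cX$, with
\[
R\Gamma(\cX_F,\cM(n,n'))=M_F(n)/M_F(n').
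\]
There are natural maps $\cM(n,n')\to\cM(m,m')$ for $m\le n$ and $m'\le n'$, and exact sequences
\begin{equation}\label{eq:dev}
0\to\cM(n',n'')\to\cM(n,n'')\to\cM(n,n')\to0 .
\end{equation}
For integers $N\le N'$ we write $\cM(N,N')=\cM(N\one,N'\one)$.

Let $\supp\pi\subset\cX$ be the union of the supports of the $\tM_F/\hbar$. It is closed and $\rG$-stable, and all the sheaves $\cM(n,n')$ are supported on it. Taking induced filtrations shows that $\supp\pi'\subset\supp\pi$ for every subquotient $\pi'$ of $\pi$.

\subsection{A criterion for finite presentation}
The following is analogous to Brown's criterion for groups \cite{Bro}.

\begin{prop}\label{prop:crit}
Suppose that there is $c\ge0$ such that, for all large $N$ and all $N'\gg N$, the map
\[
H^i(\cX,\cM(N,N'))\to H^i(\cX,\cM(N-c,N'-c))
\]
is zero for $i=0,1$. Then $\pi$ is finitely presented.
\end{prop}
\begin{proof}
Let $\pi_F(N)\subset\pi$ be the annihilator of $M_F(N\one)$. It is finite dimensional and increases with $F$ and $N$. Form the chain complex on the barycentric subdivision
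\[
C_k(N)=\bigoplus_{F_0\subsetneq\dots\subsetneq F_k}\pi_{F_0}(N).
\]
Its terms are compactly induced from finite dimensional representations of $\rK\rZ$, so $H_0C(N)$ is finitely presented. The building is contractible, so $C(\infty)=\bigcup_NC(N)$ is a resolution of $\pi$.

The dual of $C(N')/C(N)$ is the \v Cech complex of $\cM(N,N')$ for the poset of acyclic open sets $\cX_F$. Each point lies in a smallest $\cX_F$, so this complex computes $R\Gamma(\cX,\cM(N,N'))$. Letting $N'\to\infty$, we find that
\[
H_i(C(\infty)/C(N-c))\to H_i(C(\infty)/C(N))
\]
is zero for $i=0,1$ and large $N$.

For $i=0$ this map is also surjective, so $H_0C(N)\to\pi$ is surjective. For $i=1$ it says that the kernel of $H_0C(N-c)\to\pi$ dies in $H_0C(N)$. Hence $\pi$ is a direct summand of $H_0C(N)$ for large $N$.
\end{proof}

\section{The nilpotent locus}

\subsection{Explicit local charts}
Every point of $\cX$ is conjugate to a point of $D_{x_0}\cap\cX_C$. On this set put $h_3=-h_1-h_2$, $\theta_i=t_i^{(p-1)^2/p}$, and
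\[
Y_0=\pma{h_1&P_1&Q_0\\ \theta_1Q_1^{1/p}&h_2&P_2\\ \theta_1\theta_2P_0^{1/p}&\theta_2Q_2^{1/p}&h_3},\qquad
Y_1=\pma{h_1^p&(\theta_1P_1)^p&(\theta_1\theta_2Q_0)^p\\ Q_1&h_2^p&(\theta_2P_2)^p\\ P_0&Q_2&h_3^p}.
\]
Let $Y=Y_0+TY_1$, with $T$ an indeterminate.

A point with facet $\{x_0\}$ is a traceless matrix $X$ up to scaling. Its entries, normalized to have degree $\one$, satisfy
\begin{equation}\label{eq:conj}
Y_0=\mathsf dX\mathsf d^{-1},\qquad Y_1=\mathsf dX^{(p)}\mathsf d^{-1},\qquad \mathsf d=\diag(1,t_1^{p-1},(t_1t_2)^{p-1}).
\end{equation}
When we describe a single point, we scale its non-zero $t_i$ to $1$. For the facets $\{x_0\}$ and $\{x_0,x_2\}$ we then have, respectively,
\[
Y=X+TX^{(p)},\qquad Y=\pma{A+TA^{(p)}&w\\ Tw'&h_3+Th_3^p},
\]
where $A$ is the upper left $2\times2$ block of $Y_0$, $w=(Q_0,P_2)^{\mathsf t}$ and $w'=(P_0,Q_2)$.

Facets containing $x_0$ correspond to partial flags in $\Fp^3$, with $C$ corresponding to $\langle\e_3\rangle\subset\langle\e_2,\e_3\rangle$. At a point with facet $F$, we view $Y$ as acting on the direct sum of the graded pieces of this flag, which we call \emph{blocks}. A subspace is \emph{graded} if it is the sum of its intersections with the blocks. The pointwise stabilizer of $F$ acts on $Y$ through conjugation by rational block diagonal matrices.

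We use two more symmetries. The element $\Pi:\e_1\mapsto\e_2\mapsto\e_3\mapsto p^{-1}\e_1$ raises the indices of $x_i,t_i,P_i,Q_i$ by one. The automorphism $\iota$ of $\rG$ given by the inverse of the transpose along the antidiagonal fixes $x_0$ and exchanges $x_1$ and $x_2$. In the coordinates transported by $\Pi$, the matrix $Y$ on the edge $\{x_0,x_1\}$ is $\left(\begin{smallmatrix}h_3+Th_3^p&w'\\ Tw&A+TA^{(p)}\end{smallmatrix}\right)$, which is conjugate to the one above. Together with the symmetry of \eqref{eq:chamber} below, this shows that the following notions do not depend on the vertex from which a point is viewed.

\begin{defn}
Let $\cZ\subset\cX$ be the closed $\rG$-stable subset on which $Y$ is nilpotent. A point of $\cZ$ is \emph{unstable} if $Y_0$ and $Y_1$ preserve a common non-zero proper graded rational subspace, and \emph{stable} otherwise. Let $\cZ^s$ be the set of stable points. An admissible representation $\pi$ is \emph{nilpotent} if $\supp\pi\subset\cZ$.
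\end{defn}

Put $\Delta=\tr(Y_0^2Y_1^2)$. It is a function of degree $(2p+2)\one$ on all of $D_{x_0}$. At the vertex, put
\[
\Theta=\tr\big(XX^{(p)}X^{(p^2)}\big)+\tr\big(XX^{(p^2)}X^{(p)}\big).
\]

\begin{prop}\label{prop:class}
At an unstable point, $Y$ is strictly triangular for a complete flag of graded rational subspaces. The stable points of $\cZ$ are listed below, each with a \emph{color} in $\Z/3$.
\begin{enumerate}
\item Facet $\{x_0\}$. Color $0$: $\Delta\ne0$; here $X$ has rank two and $\Theta=0$. Color $2$: $X=v\otimes\lambda$ with $\lambda=\det(v,v^{(p)},\cdot)$ and $\delta(v)\ne0$; here $\Theta=\delta(v)^{p+2}$. Color $1$: the images under $\iota$ of the points of color $2$.
\item Facet $\{x_0,x_2\}$. Write $A=\alpha\otimes\det(\alpha,\cdot)$. Color $0$: $\delta(\alpha)\ne0$ and $w\parallel\alpha^{(p)}$. Color $2$: $\delta(\alpha)\neq0$ and $w\parallel\alpha$. Color $1$: $A=0$, $w'w=0$ and $\delta(w)\delta(w')\ne0$.
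\item Facet $C$. Color $i$: $P_i=Q_i=0$ and the other four $P_j,Q_j$ are non-zero.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Suppose that $X$ has rank two. Choose a basis in which $X^{(p)}$ is the upper Jordan block $J$. The equations $\tr(J^2X)=\tr(JX)=\tr(JX^2)=0$ read
\[
X_{31}=0,\qquad X_{21}=-X_{32}=:\omega,\qquad \omega(X_{11}-X_{33})=0,
\]
and $\Delta=-\omega^2$. If $\omega=0$, then $X$ and $X^{(p)}$ have the same kernel flag, which is therefore rational. If $\omega\ne0$, they have no common proper invariant subspace, and $X_{11}=X_{33}$. In that case $X^{(p^2)}$ satisfies the same conditions, so it also has equal first and last diagonal entries. Polarizing the identity $\tr(JX^2)=\omega(X_{11}-X_{33})$ gives $\Theta=0$.

Suppose that $X=v\otimes\lambda$. The equations are $\lambda(v)=0$ and $\lambda(v^{(p)})\lambda^{(p)}(v)=0$. If $v$ or $\lambda$ spans a rational line, we get the required flag. Otherwise, up to $\iota$ and rescaling, $\lambda=\det(v,v^{(p)},\cdot)$ with $\delta(v)\ne0$. Then $\delta(\lambda)\neq0$ too. An invariant subspace contains $v$ or lies in $\ker\lambda$, so the point is stable. Finally $\Theta=\lambda(v^{(p^2)})\lambda^{(p^2)}(v^{(p)})\lambda^{(p)}(v)=\delta(v)^{p+2}$.

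(2) Setting $T=0$ shows that $A$ is nilpotent and $h_3=0$. The remaining equations are
\[
w'w=\delta(\alpha)^2,\qquad w'(\alpha)\det(\alpha,w)=0,\qquad w'(\alpha^{(p)})\det(\alpha^{(p)},w)=0 .
\]
If $\delta(\alpha)\ne0$, they give colors $0$ and $2$. If $\delta(\alpha)=0$ and we are not in color $1$, then $w=0$, or $w'=0$, or a single rational line contains $\alpha$ and $w$ and is killed by $w'$. Each case gives a flag. The listed points are stable because $\delta(w)\delta(w')\ne0$.

(3) The equations are
\begin{equation}\label{eq:chamber}
h=0,\qquad P_0Q_0+P_1Q_1+P_2Q_2=0,\qquad P_0P_1P_2=Q_0Q_1Q_2=0 .
\end{equation}
If all $P_iQ_i$ vanish, the directed graph of non-zero entries of $Y$ has no cycle. Otherwise we get the listed points, for which this graph is strongly connected.
\end{proof}

We transport colors by $\rG$ in the same way as types. Direct substitution shows that a stable point of $D_{x_0}$ has color $0$ exactly when $\Delta\ne0$, and that $\iota$ exchanges the colors $1$ and $2$.

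\subsection{The unstable locus}
For $\gamma\in\Q^3$, the \emph{$\gamma$-weight} of an element of degree $n$ is $\sum\gamma_in_i$. If $\sum\gamma_i=p-1$, then by \eqref{eq:deg} the weights of $h_a,P_i,Q_i,t_i$ are
\[
p-1,\qquad(p-1)(1+\gamma_i),\qquad(p-1)(p-\gamma_i),\qquad-\gamma_i .
\]

Let $z\in D_{x_0}$ be unstable. If $Y=0$, put $r(z)=0$. Otherwise consider $\operatorname{im}Y_0+\operatorname{im}Y_1$ and $\ker Y_0\cap\ker Y_1$. Let $\mathfrak f(z)$ consist of the first if it is a graded rational line, and of the second if it is a graded rational plane. Put $r(z)=1$ if both occur and $r(z)=2$ if exactly one occurs. If neither occurs, put $r(z)=3$ and let $\mathfrak f(z)$ be the flag of Proposition \ref{prop:class}, which is then unique.

The flag $\mathfrak f(z)$ filters each block, so it refines the facet of $z$ to a facet $F^+$. A \emph{piece} is either the set $\{r=0\}$, or the set of points with given $r\ge1$, given $F^+$, and given flag induced by $\mathfrak f$ on the sum of the blocks of $F^+$.

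Conjugate by $\rK$ so that $F^+\subset C$. Then $\mathfrak f$ consists of coordinate subspaces, and $t_a$ may be non-zero only if every member of $\mathfrak f$ containing $\e_a$ contains $\e_{a+1}$. Going through the coordinate flags gives the following list, where $\{i,j,k\}=\Z/3$. The piece is the subset of $D_{x_0}\cap\cX_C$ where the stated condition holds and all coordinates of positive $\gamma$-weight vanish.
\begin{equation}\label{eq:table}
\begin{array}{c|l|l}
r&\text{condition}&(\gamma_i,\gamma_j,\gamma_k)\\ \hline
1&P_i\ne0&(-1,\ p/2,\ p/2)\\
1&Q_i\ne0&(p,\ -1/2,\ -1/2)\\
2&P_iQ_j\ne0,\ t_k=0&(-1,\ p,\ 0)\\
2&t_k\ne0,\ \text{and }\delta(P_i,Q_j)\ne0\text{ after scaling $t_k$ to $1$}&(-1,\ p,\ 0)\\
3&Q_jQ_k\ne0&(-p-1,\ p,\ p)\\
3&P_jP_k\ne0&(p+1,\ -1,\ -1)
\end{array}
\end{equation}
In each chart, the piece $\{r=0\}$ has the same description with $\gamma=(p-1)\eps_0$ and no condition.

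\begin{lem}\label{lem:order}
The pieces can be ordered so that every initial union of them is closed in $D_{x_0}$.
\end{lem}
\begin{proof}
For $r(z)\geq1$, choose a graded rational basis adapted to $\mathfrak f(z)$ and numbered in the order of the blocks. Let $\operatorname{inv}(z)$ be the number of pairs $a<b$ in different blocks such that some member of $\mathfrak f(z)$ contains $\e_a$ but not $\e_b$. This number is constant on pieces.

Let $z$ specialize to $z'$ along a valuation ring, in the chart $\cX_C$. At the generic point the rational structure is $\mathsf d\,\Fp^3$, where $\mathsf d$ is as in \eqref{eq:conj} with the vanishing $t_i$ replaced by $1$. The limit of $\mathfrak f(z)$ is its associated graded for the flag of the facet of $z'$. It is again rational. So $z'$ is unstable and $r(z')\le r(z)$, and in case of equality this limit is $\mathfrak f(z')$.

Assume $r(z')=r(z)$. The pairs lying in different blocks of $z$ contribute equally to $\operatorname{inv}(z)$ and $\operatorname{inv}(z')$, so $\operatorname{inv}(z')\ge\operatorname{inv}(z)$. Equality means that, inside each block of $z$, every member of $\mathfrak f(z')$ is nested with every member of the flag of the facet of $z'$. Passing to the associated graded preserves the dimensions of these intersections, so the same holds for $\mathfrak f(z)$. Then $z$ and $z'$ lie in the same piece. Since pieces are constructible, we may order them by increasing $r$ and then by decreasing $\operatorname{inv}$.
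\end{proof}

In particular $\cZ^s$ is open in $\cZ$.

\begin{prop}\label{prop:unst}
Let $\pi$ be nilpotent. For all large $N$ and all $N'\ge N$, restriction gives an isomorphism
\[
R\Gamma(\cX,\cM(N,N'))\simeq R\Gamma(\cZ^s,\cM(N,N')).
\]
\end{prop}
\begin{proof}
By \eqref{eq:dev}, equivariance and Lemma \ref{lem:order}, it suffices to show that $\cM(n,n+\eps_0)$ has no cohomology with supports in a piece, for $n\in N\one+\{0,1\}^3$ and $N$ large.

A piece in \eqref{eq:table} is obtained by inverting a function of weight zero and setting some coordinates of weight $\ge0$ to zero. The remaining coordinates have weight $\le0$. The corresponding local cohomology of the polynomial ring $\tL_C/t_0$ is spanned by monomials with negative exponents in the vanishing coordinates, so its weights are $\le0$. Using a finite graded free resolution, we see that the weights in the local cohomology of $\tM_C/t_0$ are bounded above. But degree $n$ has weight $(p-1)N+O(1)$. For $r=0$, apply the same argument on each $\cX_F$ with $x_0\in F$.
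\end{proof}

\subsection{The stable locus}
Near a stable point there are homogeneous units whose degrees span $\Q^3$. Homogeneous primes then correspond to primes of the degree zero part. Using the group $U_{x_0}^{p^m}$ in every chart, we can therefore view $\cZ^s\cap D_{x_0}$ as a reduced scheme $S$ of finite type over $\F$. The choice of $m$ changes $S$ only by a finite radicial morphism.

The elements of degree $n$ define a $\Q$-line bundle $\cO(n)$ on $S$. For $i=1,2$, the function $t_i$ is a section of $\cO(-\eps_i)$. We denote its divisor by $B_i$, and call $B_1\cup B_2$ the \emph{boundary}.

The coefficients of $\tr Y^2$ and $\tr Y^3$ give only five equations, because $\tr Y_1^k=(\tr Y_0^k)^p$. So every component of $S$ has dimension at least $10-5-3=2$. By Proposition \ref{prop:class}, edges contribute curves to $S$ and chambers contribute finitely many points. Hence the points with facet $\{x_0\}$ are dense. Among them, those of a given color form an affine variety, on which $\Delta$ or $\Theta$ is invertible.

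\begin{lem}\label{lem:proper}
The scheme $S$ is a proper surface.
\end{lem}
\begin{proof}
We use the valuative criterion, in the manner of \cite{Lan}. By density, we may start from a stable matrix $X$ over a valued field. An integral point of a chart extending $X$ is given by the valuation $\sigma$ of a scalar multiplying $X$, and by $\xi=\val\mathsf d\in\mathbf R^3/\mathbf R$. The integrality of $P,Q,h$ reads
\begin{equation}\label{eq:int}
\val X_{ab}+\sigma\ge\varphi(\xi_b-\xi_a)\quad\text{for all }a,b,\qquad\text{where }\varphi(u)=\max(u,u/p).
\end{equation}
This description is invariant under permutations, so it is valid in all six charts of an apartment through $x_0$. Equality holds in \eqref{eq:int} exactly when the $(a,b)$ entry of the reduction of $Y$ is non-zero.

For uniqueness, take two solutions with stable reduction. They lie in a common apartment; call them $(\sigma,\xi)$ and $(\sigma',\xi')$ with $\sigma'\le\sigma$. Put $\eta=\xi'-\xi$. Since $\varphi$ is strictly increasing, $\eta_b\le\eta_a$ whenever equality holds for $(\sigma,\xi)$ at $(a,b)$. So the reduction of $Y$ preserves the span of the $\e_a$ with $\eta_a$ maximal. By stability $\eta$ is constant, and then $\sigma'=\sigma$.

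For existence, note that $X$ preserves no proper rational subspace. So the least $\sigma$ allowed by \eqref{eq:int} tends to infinity with $\xi$. Take a solution with $\sigma$ minimal among all charts. Suppose that its reduction is unstable, and let $\gamma$ belong to its piece. Multiply each coordinate of weight $e$ by $u^{-e}$, where $\val u>0$ is small. The point stays integral and $\sigma$ drops by $(p-1)\val u$, a contradiction.

So $S$ is proper. Each component meets the boundary, because its part with facet $\{x_0\}$ is not complete: by Proposition \ref{prop:class}, that part is affine or is contained in the affine set where a homogeneous combination of powers of $\Delta$ and $\Theta$ is non-zero. The boundary has dimension one, so $S$ has dimension two.
\end{proof}

Let $S_j\subset S$ be the set of points of color $j$. In valuation computations we write $c_i=(p-1)\val t_i$.

\begin{lem}\label{lem:color}
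Each $S_j$ is closed. On the normalization of $S_2$, the divisor of $\Theta$ is $-(p-1)^2(\frac12B_1+B_2)$.
\end{lem}
\begin{proof}
By density, it suffices to show that a point with facet $\{x_0\}$ specializes only to points of its own color.

\emph{Color $2$.} Let $X=v\otimes\det(v,v^{(p)},\cdot)$. After a rational change of basis and scaling, $\val v=(a+b,a,0)$ with $a,b\ge0$, and coordinates of equal valuation have $\Fp$-independent leading terms. Then $\val\delta(v)=(p+1)a+b$ and
\[
\val X=\pma{2a+b&2a+2b&(p+2)a+2b\\ 2a&2a+b&(p+2)a+b\\ a&a+b&(p+1)a+b}.
\]
Take $\sigma=-2a-\frac{2b}{p+1}$, $c_1=\frac{2pb}{p+1}$ and $c_2=pa$. Then $P_0,Q_0,P_1,Q_1$ are units, while $P_2$, $Q_2^{1/p}$ and the $h$'s have valuation at least $\frac{p-1}{p+1}b$.

If $a,b>0$, the reduction is the point of color $2$ with facet $C$. If $a>0=b$, it has facet $\{x_0,x_2\}$, with $A\neq0$, and the image of $Y_0$ is the non-rational line $(v_1:v_2:0)$. If $b>0=a$, it has facet $\{x_0,x_1\}$, its $2\times2$ block is zero, and $(Q_1:P_0)=(v_2^p:v_3^p)$ is not rational. In all cases the reduction is stable of color $2$, so it is the limit of $X$ in $S$. At this integral point,
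\[
\val\Theta=(p^2+p+1)\sigma+(p+2)\big((p+1)a+b\big)=-(p-1)\big(\tfrac12c_1+c_2\big).
\]
This gives the divisor of $\Theta$. Color $1$ follows by applying $\iota$.

\emph{Color $0$.} Suppose that $\Delta$ has a zero on the closure of the points of color $0$ with facet $\{x_0\}$. It then vanishes on a curve, hence at a point $z$ whose facet is a vertex or an edge. A vertex is impossible, since $\Theta$ vanishes in color $0$ and not in the other colors. So we may assume that $z$ has facet $\{x_0,x_2\}$.

Choose an integral point with $t_1=1$ which reduces to $z$ and whose generic point has facet $\{x_0\}$ and color $0$. Put $\theta=\theta_2$, $a=h_3$, $u=w^{(1/p)}$ and $\mu=w'^{(1/p)}$. The conjugates by $\mathsf d$ of $X,X^{(p)},X^{(p^2)}$ are
\[
\pma{A&w\\ \theta\mu&a},\qquad\pma{A^{(p)}&\theta^pw^{(p)}\\ w'&a^p},\qquad\pma{A^{(p^2)}&\theta^{p+p^2}w^{(p^2)}\\ \theta^{-p}w'^{(p)}&a^{p^2}} .
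\]
Reduce $\theta^p\Theta=0$ modulo $\theta^p$ and take $p$th roots. This gives
\begin{equation}\label{eq:theta}
w'(A+a)u\equiv0\pmod\theta .
\end{equation}
If $z$ has color $2$, the left side reduces to $w'(\alpha)\det(\alpha,u)\ne0$, a contradiction.

If $z$ has color $1$, choose $\rho$ with $|\rho|=\max(|A|,|\theta|^{1/2})<1$. The equation $\tr(Y_0Y_1)=0$ gives $w'w=O(\rho^{p+1})$. Then $\tr(Y_0^2Y_1)=\tr(Y_0Y_1^2)=0$ give
\[
w'Aw=O(\rho^{p+2}),\qquad(\mu Au)^p=O(\rho^{2p+1}).
\]
Over the residue field, $(u,w)$ is a basis, $w'$ kills $w$, and $\mu$ kills $u$. So the reduction of $A/\rho$ is diagonal in this basis. By \eqref{eq:theta} it has the form $\diag(\beta,0)$. After conjugating by $\diag(\rho,\rho,1)$, the matrix $Y_0/\rho$ reduces to
\[
(\beta)\oplus\pma{0&1\\ \theta\mu(w)/\rho^2&-\beta}.
\]
This matrix is nilpotent, so $A/\rho$ and $\theta/\rho^2$ both reduce to zero. This contradicts the choice of $\rho$.
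\end{proof}

Since the $D_y$ form a locally finite closed cover, $\cZ^s$ is the disjoint union of three open subsets $\cZ^s_j$, one for each color.

\begin{prop}\label{prop:ample}
For $N\gg0$, the $\Q$-line bundle $\cO(-N\one+\eps_j)$ is ample on $S_j$. Consequently $\cO(-\one)$ is nef on $S$.
\end{prop}
\begin{proof}
We first show that the degree is positive on each boundary curve of $S_j$. By symmetry, assume that its generic point has facet $\{x_0,x_2\}$. Let $e>0$ be the degree of $B_1$ on it. We have rational sections $A,w,w'$ of degrees $\one$, $(1,1,p)$, $(p,p,1)$, given in the chart $\cX_C$ by
\[
A_{12}=P_1t_1^{p-1},\quad A_{21}^p=Q_1t_1^{1-p},\quad w=(Q_0t_1^{p-1},P_2)^{\mathsf t},\quad w'=(P_0t_1^{1-p},Q_2).
\]
Up to $\Fp^\times$, the sections $\delta(w)$, $\delta(w')$ and $w'w$ do not depend on the chart. We compute their valuations at the points of $B_1$, where $P_i$ and $Q_i$ are units for $i\ne j$.

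If $j=1$, then $\val\delta(w)=c_1$ and $\val\delta(w')=-pc_1$. The product $\delta(w)\delta(w')$ has degree $(p+1)^2\one$ and is a unit away from $B_1$. So $\deg\cO(\one)<0$.

If $j=0$ or $2$, then $\val\alpha=(c_1/2,-c_1/2p)$. So $w'w=\delta(\alpha)^2$ is a unit everywhere, and $\deg\cO(\one)=0$. From $w\parallel\alpha^{(p)}$ with $P_2$ a unit, or $w\parallel\alpha$ with $Q_0$ a unit, we get $\val\delta(w)=(p+1)c_1/2$. Hence $\deg\cO(1,1,p)=(p-1)e/2$. Since $\deg\cO(\eps_1)=-e$, we obtain $\deg\cO(\eps_2)=\deg\cO(\eps_0)=e/2>0$.

Next we show that our bundle is numerically a combination of $B_1$ and $B_2$ with positive coefficients. On $S_0$ the section $\Delta$ is a unit, so the bundle is equivalent to $B_1+B_2$. On $S_2$, Lemma \ref{lem:color} shows that it is equivalent to
\[
\frac{N(p-1)^2}{p^2+p+1}\big(\tfrac12B_1+B_2\big)-B_2 .
\]
The case of $S_1$ is symmetric.

The complement of the boundary in $S_j$ is affine, so the bundle has positive degree on every curve. Its self-intersection is a positive combination of its degrees on boundary curves. The Nakai--Moishezon criterion gives ampleness, and nefness follows by letting $N\to\infty$.
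\end{proof}

\subsection{Representations of small dimension}

\begin{prop}\label{prop:small}
If $\pi$ is nilpotent and $\dim\pi^\vee\le2$, then $\supp\pi$ contains no stable point.
\end{prop}
\begin{proof}
\emph{Step 1: comparing ranks along an edge.} Let $x=x_0$, $y=x_2$ and $\tM=\tM_{\{x,y\}}$. Since $M/M_{\{x,y\}}(N,N)$ has dimension $O(N^2)$, the modules $\tM/t_x$ and $\tM/t_y$ have Krull dimension at most $3$. Let $r_x$ and $r_y$ be the ranks of $\gr_xM$ and $\gr_yM$ over $\F[w]=\F[Q_0,P_2]$. They are finite. The element $\diag(p^{-1},p^{-1},1)$ carries $\gr_xM$ to $\gr_yM$ and $w^{(p)}$ to $w$. Hence $r_y=p^2r_x$.

Let $\mu$ be the rank of the part of $\gr_yM$ supported on the plane where all coordinates except $w$ vanish. The group $\exp(p^{-1}\Zp E_{13}+p^{-1}\Zp E_{23})$ fixes $y$, commutes with $w$, and moves this plane to $p^2$ distinct planes. So $p^2\mu\le r_y$, that is, $\mu\le r_x$.

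Invert the non-zero homogeneous elements of $\F[w]$ in $\tM/t_x$ and $\tM/t_y$. As $w$ has degree $(1,p)$, the results amount to modules $V$ and $W$ over a polynomial ring over $\F(Q_0/P_2)$, graded by $pn_x-n_y$. They have Krull dimension at most one. In this grading $t_x$ has degree $-p$, $t_y$ has degree $1$, and the other variables have positive degree.

The support of $W$ is contained in a finite union of the $t_x$-axis, curves in $\{t_x=0\}$, and closed $\mathbf G_m$-orbits on which $t_x$ is invertible. Discard the summand supported on these closed orbits. Computing the Koszul homology of $(t_x,t_y)$ on $\tM$ in two ways gives
\[
\dim V_j-\dim V_{j-1}=\dim W_j-\dim W_{j+p}.
\]
For $j\ll0$ we have $V_j=0$, and $p$ consecutive $W_j$ have total dimension $\mu$. Summing gives $\dim V_j\le\mu$ for all $j$. On the other hand, for $j\gg0$ the space $V_j$ surjects onto $V[1/t_y]_j$, which has dimension $r_x\ge\mu$.

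So all these inequalities are equalities. It follows that the $t_y$-torsion of $V$ is finite dimensional, and that the $p^2$ planes, which are unstable, are the only components of the support of $\gr_yM$ dominating the $w$-plane.

\emph{Step 2: $S\cap\supp\pi$ is finite.} A boundary curve of $S$ with generic facet $\{x,y\}$ dominates the $w$-plane, by Proposition \ref{prop:class}(2). If it lay in $\supp\pi$, then $V$ would have infinite dimensional $t_y$-torsion. All edges are conjugate, so $\supp\pi$ contains no boundary curve.

Any other curve in $S\cap\supp\pi$ gives an irreducible two-dimensional cone of matrices $X$. By Step 1 and conjugation, for every rational vector $\e$ the direction of $X\e$ modulo $\e$ is constant on this cone. So for general $X,X'$ in the cone, the cubic form $\det(\e,X\e,X'\e)$ vanishes on $\Fp^3$. As $p\ge5$, it vanishes identically.

If $X$ and $X'$ have rank one, this forces them to have the same image. By Proposition \ref{prop:class}(1) they are then proportional. If $X$ has rank two, write $X'\e=a(\e)\e+b(\e)X\e$. The functions $a,b$ are homogeneous of degree zero and regular off the line $\ker X$, so they are constant. Since $X'$ is traceless, $X'=bX$. Both cases contradict the dimension of the cone.

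\emph{Step 3.} By Step 2 and Proposition \ref{prop:unst}, for large $N$ the cohomology of $\cM(N,N')$ sits in degree zero. It is the product of the finite dimensional stalks at the stable points of $\supp\pi$. In the notation of Proposition \ref{prop:crit}, the maps $H_0C(N)\to H_0C(N')$ are therefore injective, and the cokernel is the direct sum of the duals of these stalks. This cokernel is a subquotient of $\pi$.

Suppose that $z\in\supp\pi$ is stable, say $z\in D_{x_0}\cap\cX_C$. The localization of $\tM_C/t_0$ at $z$ is non-zero in all degrees in some coset of a finite index subgroup of $\Z^3$. By \eqref{eq:dev}, the stalk of $\cM(N,N')$ at $z$ is non-zero for $N'\gg N$. The stabilizer $H$ of $z$ is open and compact modulo $\rZ$, and $\pi$ has a subquotient $\cind_H^{\rG}\tau$ with $\tau\ne0$. This representation is not admissible, since each of the infinitely many double cosets in $H\backslash\rG/U_C$ supports a non-zero $U_C$-invariant vector. But subquotients of $\pi$ are admissible because $\Lambda(U_C)$ is Noetherian.
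\end{proof}

\section{Global methods}

\subsection{Infinitesimal characters in families}
Let $U=U_C$, and let $D(U)$ be its algebra of locally analytic distributions. Let $R$ be a complete local Noetherian ring with residue field $\F$, and let $R^{\mathrm{rig}}$ be the ring of functions on its rigid generic fiber. We say that a finitely generated $R[\![U]\!]$-module $\bM$ \emph{has an infinitesimal character} if the center of the enveloping algebra of $\mathfrak{sl}_3$ acts on
\[
(R^{\mathrm{rig}}\widehat\otimes D(U))\otimes_{R[\![U]\!]}\bM
\]
through a homomorphism to $R^{\mathrm{rig}}$. The next proof follows the approach of \cite{Sor1}, which builds on \cite{ST}; see also \cite{Sor2}.

\begin{prop}\label{prop:cas}
Suppose that $\bM$ is $p$-torsion free and has an infinitesimal character. If $\pi$ is an admissible representation of $\rG$ with $\pi^\vee\simeq\bM/\mathfrak m_R\bM$ as $\Lambda(U)$-modules, then $\pi$ is nilpotent.
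\end{prop}
\begin{proof}
We may assume that $R=W(\F)[\![s]\!]$ for a finite set of variables $s$. Put $B=R[\![U]\!]$ and $M=\pi^\vee$.

\emph{Step 1: a filtration on $\bM$.} The $s$-adic graded module of $\bM/p$ is finitely generated over $\Lambda(U)[s]$. Give it a good filtration with $s$-homogeneous generators, and let $G$ be the reduction modulo $\hbar$ of the resulting $\tL_C[s]$-module. The part of $G$ of $s$-degree zero is $\tM_C/\hbar$ for a good filtration on $M$.

Take the first three terms of a graded free resolution of this $\tL_C[s]$-module. Each basis vector has a degree $\nu\in\Z^3$ and an $s$-degree $\sigma\ge0$. Set $t=1$, lift to the beginning of a resolution of $\bM/p$, and then to the beginning $F_2\to F_1\to F_0$ of a resolution of $\bM$ over $B$. The last lift exists because $\bM$ is $p$-torsion free. Each matrix entry has the form $\partial^0+\partial^1+p\partial^2$, where $\partial^0$ is the monomial by monomial lift of the original entry and $\partial^1$ has higher order in $s$.

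Fix $a$ such that $p^a$ exceeds all the $\sigma$. For $m\gg0$ put $q=p^m$ and $\omega=(p-1)q$. Filter $B$ by the degrees \eqref{eq:deg} together with
\[
d(p)=\omega\one,\qquad d(s)=p^{m-a}\one .
\]
The proof of Lemma \ref{lem:rees}(1) applies, since $\omega>2p$. It shows that the Rees ring of $B$ modulo $\hbar$ is $(\tL_C/\hbar)[s,\tau]$, where $\tau$ is the symbol of $p$.

Give each basis vector the degree $\nu+\sigma p^{m-a}\one$. For large $m$, the terms $\partial^1$ and $p\partial^2$ are divisible by $\hbar$ in the Rees complex of $F_\bullet$. Modulo $\hbar$, that complex is thus the original one tensored with $\F[\tau]$, so it is exact in the middle. Hence its cokernel has no $\hbar$-torsion. It defines a filtration on $\bM$ whose Rees module modulo $\hbar$ is $G[\tau]$.

Invert $p$ and complete. We obtain a filtered module $\widehat\bM$ over a filtered ring $\widehat B$, whose Rees module modulo $\hbar$ is $G[\tau^{\pm1}]$. The ring $R^{\mathrm{rig}}\widehat\otimes D(U)$ consists of the series in $s$ and the $b_i$ that converge on the open unit polydisc, so it maps to $\widehat B$. Thus a central element $z$ of the enveloping algebra acts on the image of $\bM$ as an element $\zeta(z)\in R^{\mathrm{rig}}$. The ratio of $d(s)$ to $d(p)$ does not depend on $m$. So $\zeta(z)$ has degree at least $-c\,\omega\one$, with $c$ independent of $m$.

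\emph{Step 2: symbols of Casimir elements.} Let $b$ be one of $P_i,Q_i,h_a$. In $\log(1+b)=\sum(-1)^{k-1}b^k/k$, the $k$th term has $y$-degree $kd_y(b)-v_p(k)\omega$. The minimum is $qd_y(b)-m\omega$, and it is attained exactly when $kd_y(b)\in\{q,pq\}$.

Let $\mathbf E$ be the matrix with entries $p(E_{ab}-\frac13\delta_{ab})$ in the enveloping algebra, where $\delta_{ab}$ is the Kronecker symbol. Its $(a,b)$ entry has $y$-degree $q-m\omega+\omega v_y(E_{ab})$. Keeping the terms of minimal $x_0$-degree shows that its symbol modulo $t_0$ is
\[
\tau^{-m}\big(Y_0^{(q)}+\tau^{-1}Y_1^{(q)}\big).
\]
For $k=2,3$, the element $z=\tr\mathbf E^k$ is central and has degree $k(q-m\omega)\one$. For large $m$ this is smaller than the degree of $\zeta(z)$. So the symbol of $z$ kills $G[\tau^{\pm1}]$, and each of its coefficients in $\tau$ kills $G$.

Therefore $\tr Y^2=\tr Y^3=0$ on the support of $\tM_C/t_0$. As $\tr Y=0$ and $p\ge5$, the matrix $Y$ is nilpotent there. Since $\supp\pi$ is $\rG$-stable, it lies in $\cZ$.
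\end{proof}

\subsection{Global setup}
Let $\rhobar:\mathrm{Gal}(\overline{\Q}_p/\Qp)\to\GL_3(\F)$ be continuous, with $\F$ large enough. It has a potentially diagonalizable lift of regular weight \cite[Theorem 6.4.4]{EG}. So \cite[\S2]{CEG} provides a complete local Noetherian ring $(R_\infty,\mathfrak m)$ and a non-zero patched module $M_\infty$ with commuting actions of $R_\infty$ and $\rG$. We put
\[
\pi(\rhobar)=(M_\infty/\mathfrak mM_\infty)^\vee .
\]
We use the following facts.
\begin{enumerate}
\item $M_\infty$ is $p$-torsion free and finitely generated over $R_\infty[\![\rK]\!]$, and $\rZ$ acts through a character with values in $R_\infty^\times$ \cite[Proposition 2.10 and \S4.22]{CEG}.
\item $M_\infty$ has an infinitesimal character in the above sense \cite[Theorem 9.27 and its proof; see also \S1.3]{DPS}.
\item If $\rhobar$ is absolutely irreducible, every irreducible subrepresentation of $\pi(\rhobar)\otimes\overline{\F}_p$ is supersingular. This is the criterion of \cite[\S\S4.4--4.5]{EGH}. An eigenvalue of a non-central fundamental Hecke operator on a Serre weight lifts to an automorphic form that is crystalline at the chosen place, and a unit eigenvalue would make the corresponding lift of $\rhobar$ reducible.
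\end{enumerate}

\begin{cor}\label{cor:nilp}
The representations in Theorem \ref{thm:intro}, and all their subquotients, are nilpotent.
\end{cor}
\begin{proof}
Apply Proposition \ref{prop:cas} to $M_\infty$ in the first case. In the second case apply it to the dual of the unit ball, with $R$ the ring of integers of the coefficient field. Passing to a subquotient can only shrink the support.
\end{proof}

\section{The main result}

We first prove the depth estimate.

\begin{prop}\label{prop:depth}
Let $\pi$ be nilpotent. There is $c\ge0$ such that the map on local cohomology
\[
H^i_z\big(\cM(n,n+\ell\eps_a)\big)\to H^i_z\big(\cM(n-c\one,n+\ell\eps_a-c\one)\big)
\]
is zero for $i\le1$, all closed points $z$ of $\cZ^s$, and all $n\in\Z^3$, $a\in\Z/3$ and $\ell\ge1$.
\end{prop}
\begin{proof}
We may assume that $a=0$ and $z\in D_{x_0}\cap\cX_C$. Write $\Lambda=\Lambda(U_C)$, $\tL=\tL_C$, $\tM=\tM_C$ and $E^b=\Ext^b_{\tL}(\tM,\tL)$. We turn right modules into left modules by $g\mapsto g^{-1}$. This replaces $Y$ by $-Y$, so it preserves $\cZ$ and $\cZ^s$.

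Let $\bar E^b$ be the quotient of $E^b$ by its $\hbar$-torsion. It is a good filtration on $\Ext^b_\Lambda(M,\Lambda)$. The latter is dual to an admissible representation of $\rG$ \cite[\S3]{Koh}, and has dimension at most $8-b$ because $\Lambda$ is Auslander regular \cite{Ven}. This representation is nilpotent, since $E^b/\hbar$ embeds in $\Ext^b_{\tL/\hbar}(\tM/\hbar,\tL/\hbar)$. By Proposition \ref{prop:small}, $z$ is not in the support of $\bar E^b/\hbar$ for $b\ge6$. Choose $c_0$ such that $\hbar^{c_0}$ kills the $\hbar$-torsion of every $E^b$.

Choose a central homogeneous $f\in\tL/t_0^\ell$ which does not vanish at $z$, kills $\bar E^b/t_0^\ell$ for $b\ge6$, and is such that $z$ is closed in $\{f\ne0\}$. Let $I$ be the local cohomology complex of $(\tL/t_0^\ell)[1/f]$ at $z$, computed with central elements. The ring $\tL/t_0^\ell$ is filtered by copies of a polynomial ring in ten variables, in which the orbit $z$ has codimension $7$. So $I$ has cohomology in degrees $\ge7$.

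The module $\tM$ is $t_0$-torsion free and has a finite free resolution. Hence the local cohomology of $\tM/t_0^\ell$ at $z$ is computed by
\[
I\otimes^L_{\tL}\tM\simeq R\Hom_{\tL}\big(R\Hom_{\tL}(\tM,\tL),I\big).
\]
This complex is filtered by the complexes $R\Hom(E^b,I)[b]$ for $0\le b\le11$. Those with $b\le5$ lie in degrees $\ge2$. For $b\ge6$ we have $R\Hom(\bar E^b,I)=0$ by the choice of $f$, so $\hbar^{c_0}$ kills the cohomology of $R\Hom(E^b,I)$. Thus $c=6c_0$ works, for every $\ell$ and $z$.
\end{proof}

\begin{thm}\label{thm:main}
Every nilpotent admissible representation of $\GL_3(\Qp)$ is finitely presented.
\end{thm}
\begin{proof}
Let $c$ be as in Proposition \ref{prop:depth} and put $\ell=3c+1$. Fix $i\in\{0,1\}$ and a color $j$, and write $H(n,n')=H^i(\cZ^s_j,\cM(n,n'))$.

\emph{Step 1.} We claim that there is $k\ge0$ such that
\begin{equation}\label{eq:zero}
H(n,n+\ell\eps_a)\to H(n-c\one,n+\ell\eps_a-c\one)
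\end{equation}
is zero for all $a\in\Z/3$ and all $n\in N\one-k\eps_j+\{0,\ell\}^3$ with $N$ large.

Both sides are products over the vertices $x$ of type $a$. These vertices are conjugate under $\SL_3(\Qp)$, so we may consider one of them. By Lemma \ref{lem:rees}(3), for $m\gg0$ the ring $\tL_F(U_x^{p^m})$ acts on $\tM_F/t_x^\ell$ through a commutative Noetherian quotient, over which this module is finite and faithful. These quotients glue for $F\ni x$. So on $\cZ^s_j\cap D_x$, all the $\cM(n,n+\ell\eps_a)$ are coherent sheaves on one scheme $\Sigma$. Its reduction is closed in a translate of one of the surfaces $S_0,S_1,S_2$.

By Lemma \ref{lem:proper} and Proposition \ref{prop:ample}, $\Sigma$ is projective, $\cO(-\one)$ is nef, and $\cO(-N_0\one+\eps_j)$ is ample for some integer $N_0$. Choose $e\geq1$ such that $\cO(n')$ is a line bundle on $\Sigma$ for all $n'\in e\Z^3$, and take $k$ divisible by $e$. For large $N$, the map of sheaves underlying \eqref{eq:zero} has the form
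\[
\cG\otimes\cL^{-1}\to\cG'\otimes\cL^{-1}.
\]
Here $\cG\to\cG'$ belongs to a finite list which is independent of $k$ and $N$, and $\cL$ is the product of $\cO(-N_0\one+\eps_j)^k$ and a nef line bundle.

Fujita's theorem \cite{Fuj} says that a coherent sheaf twisted by a large power of an ample bundle has no higher cohomology, uniformly in further nef twists. Apply it to the cohomology sheaves of the Grothendieck duals $\mathbf D\cG$ and $\mathbf D\cG'$. For large $k$, Serre duality then gives
\[
H^i(\Sigma,\cG\otimes\cL^{-1})^\vee\simeq H^0(\Sigma,\mathcal H^{-i}(\mathbf D\cG)\otimes\cL),
\]
and likewise for $\cG'$. By local duality and Proposition \ref{prop:depth}, the map $\mathcal H^{-i}(\mathbf D\cG')\to\mathcal H^{-i}(\mathbf D\cG)$ is zero. This proves the claim. We may use the same $k$ for all $i$, $j$ and $a$.

\emph{Step 2.} Write $[N,N']=H(N\one-k\eps_j,N'\one-k\eps_j)$. By \eqref{eq:dev}, the sheaf defining $[N,N+\ell]$ has a three-step filtration whose graded pieces are as in Step 1. Composing three maps that vanish on the graded pieces, we find that
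\[
[N,N+\ell]\to[N-3c,N+\ell-3c]=[N-3c,N+1]
\]
is zero for large $N$.

So for $N'\ge N+\ell$, the image of $[N,N']$ in $[N-3c,N']$ is contained in the image of $[N+1,N']$. Repeating with $N+1,N+2,\dots$, it is contained in the image of $[N'-3c,N']$. Therefore
\[
[N,N']\to[N-3c,N'-3c]
\]
is zero.

\emph{Step 3.} Put $c'=3c+k$. The map $H(N\one,N'\one)\to H((N-c')\one,(N'-c')\one)$ factors through the zero map of Step 2. This holds for each color. By Proposition \ref{prop:unst}, the hypothesis of Proposition \ref{prop:crit} holds with the constant $c'$.
\end{proof}

Theorem \ref{thm:intro} follows from Theorem \ref{thm:main} and Corollary \ref{cor:nilp}.

\begin{cor}\label{cor:ss}
Let $\rhobar$ be absolutely irreducible. Then $\pi(\rhobar)\otimes\overline{\F}_p$ contains a supersingular representation, and each of its irreducible subrepresentations is finitely presented.
\end{cor}
\begin{proof}
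This representation is non-zero and admissible, so it has an irreducible subrepresentation, which is supersingular. An irreducible subrepresentation is generated by one vector, so it is defined over a finite extension of $\F$. Apply Theorem \ref{thm:main} over that extension.
\end{proof}

\begin{cor}
Let $\pi$ be nilpotent, and let $\pi'$ be admissible with the same central character. Then $\Ext^1(\pi,\pi')$, computed among smooth representations with that central character, is finite dimensional.
\end{cor}
\begin{proof}
Write $\pi=(\cind_{\rK\rZ}^{\rG}W)/\pi_1$ with $W$ finite dimensional and $\pi_1$ finitely generated. Since $\pi'$ is admissible, both $\Hom_{\rG}(\pi_1,\pi')$ and $H^1(\rK\rZ/\rZ,\Hom(W,\pi'))$ are finite dimensional.
\end{proof}

\begin{rmk}\label{rmk:other}
The proof uses that a point of $\cZ$ is either stable or strictly triangular for a rational flag. This fails for $\GL_n(\Qp)$ with $n\ge4$: a stable $3\times3$ matrix placed in a corner is neither. Such points would have to be treated together with the Levi subgroup that they define, and we do not do this here.
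\end{rmk}

\begin{rmk}
For $\GL_2(\Qp)$, the nilpotence of $X+TX^{(p)}$ forces $X$ to be a multiple of a rational nilpotent matrix. On an edge it forces $Y$ to be strictly triangular. So the analogue of $\cZ^s$ is empty, and only the argument of Proposition \ref{prop:unst} is needed. For $\GL_3(\Qp)$ the stable locus is not empty, but it consists of surfaces. Their contribution is confined to $H^2$, which does not affect generators or relations.
\end{rmk}

\begin{thebibliography}{DLLM}
\bibitem[BL]{BL} L.~Barthel and R.~Livn\'e, \emph{Irreducible modular representations of $\GL_2$ of a local field}, Duke Math. J. 75 (1994).
\bibitem[Bre]{Bre} C.~Breuil, \emph{Sur quelques repr\'esentations modulaires et $p$-adiques de $\GL_2(\Qp)$, I}, Compositio Math. 138 (2003).
\bibitem[Bro]{Bro} K.~S.~Brown, \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987).
\bibitem[CEG+]{CEG} A.~Caraiani, M.~Emerton, T.~Gee, D.~Geraghty, V.~Pa\v sk\=unas and S.~W.~Shin, \emph{Patching and the $p$-adic local Langlands correspondence}, Camb. J. Math. 4 (2016).
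\bibitem[Col]{Col} P.~Colmez, \emph{Repr\'esentations de $\GL_2(\Qp)$ et $(\varphi,\Gamma)$-modules}, Ast\'erisque 330 (2010).
\bibitem[DLLM]{DLLM} A.~Dotto, D.~Le, B.~V.~Le Hung and S.~Morra, \emph{A note on finite length for $\GL_2$}, arXiv:2611.20896.
\bibitem[DPS]{DPS} G.~Dospinescu, V.~Pa\v sk\=unas and B.~Schraen, \emph{Infinitesimal characters in arithmetic families}, Selecta Math. 31 (2025).
\bibitem[EG]{EG} M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215 (2023).
\bibitem[EGH]{EGH} M.~Emerton, T.~Gee and F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).
\bibitem[Fuj]{Fuj} T.~Fujita, \emph{Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).
\bibitem[Her]{Her} F.~Herzig, \emph{The classification of irreducible admissible mod $p$ representations of a $p$-adic $\GL_n$}, Invent. Math. 186 (2011).
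\bibitem[Kem]{Kem} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[Koh]{Koh} J.~Kohlhaase, \emph{Smooth duality in natural characteristic}, Adv. Math. 317 (2017).
\bibitem[Lan]{Lan} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).
\bibitem[Sch]{Sch} B.~Schraen, \emph{Sur la pr\'esentation des repr\'esentations supersinguli\`eres de $\GL_2(F)$}, J. Reine Angew. Math. 704 (2015).
\bibitem[Sor1]{Sor1} R.~Sorgdrager, \emph{Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units}, arXiv:2602.08856.
\bibitem[Sor2]{Sor2} R.~Sorgdrager, \emph{Gelfand--Kirillov dimensions and the $p$-adic Langlands program}, PhD thesis, 2026.
\bibitem[SS]{SS} P.~Schneider and U.~Stuhler, \emph{Representation theory and sheaves on the Bruhat--Tits building}, Publ. Math. IH\'ES 85 (1997).
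\bibitem[ST]{ST} P.~Schneider and J.~Teitelbaum, \emph{Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem[Tel]{Tel} C.~Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).
\bibitem[Ven]{Ven} O.~Venjakob, \emph{On the structure theory of the Iwasawa algebra of a $p$-adic Lie group}, J. Eur. Math. Soc. 4 (2002).
\bibitem[Wu]{Wu} Z.~Wu, \emph{A note on presentations of supersingular representations of $\GL_2(F)$}, Manuscripta Math. 165 (2021).
\end{thebibliography}

\end{document}
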